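\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\huaB}{\mathcal B}
\newcommand{\huaD}{\mathcal D}
\newcommand{\huaF}{\mathcal F}
\newcommand{\huaL}{\mathcal L}
\newcommand{\huaP}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ch}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Span}{\operatorname{span}}

\begin{document}

\title[The asymptotic Butcher barrier]{The Butcher pre-group, the Jordan plane and the asymptotic Butcher barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

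\begin{abstract}
The least number $s(p)$ of stages of an explicit Runge-Kutta method of order $p$ is shown to satisfy
$s(p)\sim\frac{\sqrt2}{3}\,p^{3/2}$.
First, stages are expressed through the pre-group structure of the Butcher group, and the order conditions are related to a graded module over the Jordan plane. Next, a filtration of this module built from Chebyshev polynomials yields real explicit methods with $\frac{\sqrt2}{3}p^{3/2}+O(p^{4/3})$ stages. Conversely, a nilpotency theorem for pairs of filtrations shows that the constant cannot be lowered, even by diagonally implicit methods with complex coefficients. For methods with dense output the exact constant is $\frac23$. Finally, the formula for $s(p)$ is carried over to Lie group integrators by means of the Lie-Butcher post-group.
\end{abstract}

\subjclass[2020]{65L06, 65L05, 16S38, 15A22, 17B38}
\keywords{pre-group, post-group, (Lie-)Butcher group, Runge-Kutta method, order barrier, Jordan plane}

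\maketitle
\tableofcontents

\section{Introduction}

The Butcher group was created to organize the order conditions of Runge-Kutta methods. A basic question about these conditions is how many evaluations of a vector field a given order requires. We answer it up to a factor $1+o(1)$.

\subsection{Butcher groups and their pre-group structures}
One step of an $s$-stage Runge-Kutta method for $y'=f(y)$ reads
\[
k_i=hf\Big(y_0+\sum_j a_{ij}k_j\Big)\quad(1\le i\le s),\qquad y_1=y_0+\sum_i b_ik_i .
\]
Butcher \cite{Bu72} attached to each method a function on rooted trees and obtained a group from the composition of methods. Bai, Guo, Sheng and Tang \cite{BGST} showed that its law splits as $a\circ b=a+a\rhd b$, which makes it the sub-adjacent group of a pre-group. They also found a post-group underlying the Lie-Butcher group of integrators on manifolds.

The splitting isolates the expensive operation. Linear combinations cost nothing, while an evaluation of $f$ is the map $a\mapsto a\rhd\delta$, where $\delta$ is the Euler method. So the number of stages is the number of times $\rhd$ is used in approximating the exact flow.

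\subsection{Order barriers}
Let $s(p)$ be the least number of stages of an explicit method of order $p$. For $p=1,\dots,8$ its values are
\begin{equation}\label{eq:values}
1,\ 2,\ 3,\ 4,\ 6,\ 7,\ 9,\ 11.
\end{equation}
The lower bounds for $p\geq5$ are the Butcher barriers \cite{Bu65,Bu85}; see \cite[Section II.5]{HNW}. Stepanov \cite{St} recently proved $s(10)\le15$. For large $p$, Butcher \cite{Bu75} showed that $s(p)-p$ is unbounded, with an excess of logarithmic size. The published general constructions are quadratic. They include those of Cooper and Verner \cite{CV}, Gragg's extrapolation with $p^2/4+1$ stages for even $p$ \cite[Section II.9]{HNW}, and the recent methods of He and Huang \cite{HH}.

One can also ask for dense output, that is, order $p$ at every point of the step. We denote the least number of stages of such an explicit method by $d(p)$. Barriers for small $p$ were found by Owren and Zennaro \cite{OZ}.

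\subsection{An asymptotic formula from the Jordan plane}
Our main result is the following.

\begin{thm}\label{thm:main}
As $p\to\infty$,
\[
s(p)=\Big(\frac{\sqrt2}{3}+o(1)\Big)p^{3/2},\qquad d(p)=\Big(\frac23+o(1)\Big)p^{3/2}.
\]
The upper bounds are attained by real explicit methods, with error term $O(p^{4/3})$. The lower bounds hold for all diagonally implicit methods with complex coefficients.
\end{thm}

No assumption is made on the nodes or on the shape of the tableau beyond triangularity. In particular, allowing implicit diagonal entries saves only $o(p^{3/2})$ stages.

The constants have a simple origin. Multiplication by $t$ and integration $J=\int_0^t$ satisfy $tJ-Jt=J^2$, the defining relation of the Jordan plane. The conditions for order $p$ give a graded module $M$ over this algebra with $\dim M_n=\min(n+1,p-n)$. We show that the component $M_n$ costs $\sqrt{\dim M_n}$ stages on average, and
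\[
\sum_{n=0}^{p-1}\sqrt{\min(n+1,p-n)}\sim\frac{\sqrt2}{3}\,p^{3/2}.
\]
The two halves of the proof are summarized in the diagram
\[
\xymatrix@C=4.3em{
{\begin{subarray}{c}\text{Chebyshev}\\ \text{polynomials}\end{subarray}}\ar[r]^-{\text{Prop \ref{pro:cheb}}}&
{\begin{subarray}{c}\text{filtrations}\\ \text{by strips}\end{subarray}}\ar[r]^-{\text{Prop \ref{pro:realize}}}&
{\begin{subarray}{c}\text{Runge-Kutta}\\ \text{schemes}\end{subarray}}\ar[r]^-{\text{Prop \ref{pro:pair}}}&
{\begin{subarray}{c}\text{filtered}\\ \text{pairs}\end{subarray}}\ar[r]^-{\text{Thm \ref{thm:nil}}}&
{\begin{subarray}{c}\text{nilpotency}\\ \text{of }J.\end{subarray}}
}
\]

Several ingredients have precedents. Butcher's proofs of his barriers already use words in the matrix $A=(a_{ij})$ and the diagonal matrix of nodes. Filtering the space of stages by the size of trees is due to Khashin \cite{Kh}; see also \cite{St}. Solving a linearized error equation is the idea of defect correction \cite{Ste}. The three cases in Theorem~\ref{thm:nil} follow Kronecker's classification of matrix pencils.

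\subsection{Outline of the paper}
Section~\ref{sec:pre} describes stages in the Butcher pre-group and introduces Jordan modules. The upper bounds are proved in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. These two sections are independent of each other. Section~\ref{sec:lie} treats the Lie-Butcher post-group.

\smallskip\noindent
{\bf Notations.} Scalars are complex in Section~\ref{sec:lower} and real elsewhere. We write $P_n$ for the polynomials in $t$ of degree at most $n$, with $P_{-1}=0$, and $\partial=d/dt$.

\section{The Butcher pre-group, Runge-Kutta schemes and Jordan modules}\label{sec:pre}

In this section, we restate the order conditions in terms of $\rhd$. Then we introduce the two modules that govern order $p$ and dense order $p$.

\subsection{Stages in the Butcher pre-group}
For a rooted tree $\omega$, let $|\omega|$ be its number of vertices. The tree obtained by joining $\omega_1,\dots,\omega_k$ to a new root is $[\omega_1,\dots,\omega_k]$. The abelian group underlying the Butcher pre-group \cite[Section 2.2]{BGST} is the vector space $\huaB$ of functions on nonempty rooted trees. Its second product is
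\[
(a\rhd b)(\omega)=\sum_c a(P^c(\omega))\,b(R^c(\omega)).
\]
Here $c$ runs over the admissible cuts, $R^c(\omega)$ is the part containing the root, and $a$ is extended multiplicatively to the pruned forest $P^c(\omega)$. Let $\delta$ be the indicator function of the one-vertex tree $\bullet$, and put $F(a)=a\rhd\delta$. Thus
\begin{equation}\label{eq:F}
F(a)(\bullet)=1,\qquad F(a)([\omega_1,\dots,\omega_k])=a(\omega_1)\cdots a(\omega_k).
\end{equation}
Let $\huaF_n\subset\huaB$ consist of the functions vanishing on trees with fewer than $n$ vertices. The {\bf exact flow} is the curve $E(t)$ in $\huaB$ defined by $E(0)=0$ and $E'=F(E)$. Each $E(t)(\omega)$ is a constant multiple of $t^{|\omega|}$.

\begin{defi}
An $s$-stage {\bf scheme} is an $s\times s$ matrix $A=(a_{ij})$. Its {\bf stages} are the elements $k_1,\dots,k_s\in\huaB$ determined, by induction on $|\omega|$, by $k_i=F(\sum_ja_{ij}k_j)$. The scheme is {\bf explicit} if $A$ is strictly lower triangular, and {\bf diagonally implicit} if $A$ is lower triangular. It has {\bf order} $p$ if
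\[
E(1)\in\Span(k_1,\dots,k_s)+\huaF_{p+1},
\]
and {\bf dense order} $p$ if this space contains $E(t)$ for all $t$.
\end{defi}

By Butcher's theorem \cite[Section II.2]{HNW}, the method $(A,b)$ has order $p$ for all smooth systems if and only if $\sum b_ik_i\equiv E(1)$ modulo $\huaF_{p+1}$. Hence $s(p)$ and $d(p)$ are the least sizes of explicit schemes of order $p$ and of dense order $p$.

\subsection{Jordan modules}
\begin{defi}
A {\bf Jordan module} is a graded vector space $Q=\bigoplus_{n\in\mathbb Z}Q_n$ with finite-dimensional components, together with operators $h,t,J$ of degree one such that
\[
ht=th,\qquad hJ=Jh,\qquad tJ-Jt=J^2 .
\]
Submodules are always graded. The subquotient $\bigoplus_{a\le n<b}Q_n$ is denoted by $Q[a,b)$. The {\bf dual} $Q^\vee$ has components $(Q_{-n})^*$ and operators $h^{\mathsf T},t^{\mathsf T},-J^{\mathsf T}$.
\end{defi}

The dual is again a Jordan module. Induction gives
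\begin{equation}\label{eq:comm}
tJ^a=J^at+aJ^{a+1}.
\end{equation}
So $J^aQ$ is a submodule, and $J^aQ/J^{a+1}Q$ is a quotient of $Q/JQ$ up to a shift of degrees. Replacing $t$ by $t+h$ also preserves the relations.

\begin{ex}
Let $\huaP=\bigoplus_{n\ge0}P_n$. Take for $h$ the inclusion $P_n\to P_{n+1}$, for $t$ the multiplication by $t$, and put $Jf=\int_0^tf$. Then $\huaP$ is a Jordan module. For $0\le n<p$ define
\[
M_n=P_n\Big/\Big\{f\in P_n\ \Big|\ \int_0^1fg=0\ \text{ for all }g\in P_{p-1-n}\Big\}.
\]
Since $\int_0^1(Jf)g=\int_0^1f\cdot\int_t^1g$, the space $M=\bigoplus_nM_n$ is a quotient module of $\huaP[0,p)$.
\end{ex}

\begin{lem}\label{lem:M}
\begin{enumerate}
\item We have $\dim M_n=\min(n+1,p-n)$.
\item In both $M$ and $\huaP[0,p)$, the kernel of $J$ has dimension at most $2$ in each degree $n<p-1$.
\item Up to a shift of degrees, the dual of $M[\lfloor p/2\rfloor,p)$ is $\huaP[0,\lceil p/2\rceil)$ with $t$ replaced by $t+h$.
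\end{enumerate}
\end{lem}
\begin{proof}
The form $\int_0^1fg$ is positive definite, which gives (1). Since $P_{n+1}=P_0\oplus JP_n$, the cokernel of $J$ has dimension at most $1$ in each degree. The dimensions of consecutive components differ by at most $1$, so (2) follows. For $j<\lceil p/2\rceil$ the form identifies $M_{p-1-j}^*$ with $P_j$. The dual operators are the inclusion, multiplication by $t$, and $\int_1^t$. Taking $t-1$ as the new variable gives (3).
\end{proof}

\section{Strips, Chebyshev polynomials and the upper bound}\label{sec:upper}

In this section, we filter truncations of $\huaP$ by a small number of elementary modules. We then show that each factor of such a filtration is realized by one explicit stage.

\subsection{Filtrations by strips}
\begin{defi}
A {\bf strip} with {\bf node} $c\in\R$ is a finite-dimensional Jordan module, generated by one homogeneous element, on which $J=0$ and $t=ch$. The {\bf strip number} $\nu(Q)$ of a finite-dimensional Jordan module is the least integer with the following property. For every finite set $\Sigma\subset\R$, the module $Q$ has a filtration by submodules with at most $\nu(Q)$ factors, which are strips with pairwise distinct nodes outside $\Sigma$.
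\end{defi}

\begin{lem}\label{lem:nu}
We have $\nu(Q)\le\dim Q$, and $\nu(Q)\le\nu(Q')+\nu(Q/Q')$ for each submodule $Q'$. The strip number does not increase on passing to a subquotient. It is unchanged by duality, by a shift of degrees, and by replacing $t$ with $t+h$.
\end{lem}
\begin{proof}
A one-dimensional module is a strip with any node. Filtrations can be concatenated, after adding the nodes of the first one to $\Sigma$. A strip is a shift of some $\R[h]/(h^\ell)$, so its dual and its nonzero subquotients are strips with the same node. Replacing $t$ with $t+h$ adds $1$ to all nodes.
\end{proof}

The next result is the source of the square root.

\begin{pro}\label{pro:cheb}
Let $w$ be even and $1\le m\le w^2$. Then for all $\ell\ge1$,
\[
\nu\big((\huaP/h^m\huaP)[m,m+\ell)\big)\le w(\ell+2w).
\]
\end{pro}
\begin{proof}
Put $P=P_{m-1}$. For $n\ge m$, the map $\partial^{\,n-m+1}$ identifies $(\huaP/h^m\huaP)_n=P_n/P_{n-m}$ with $P$. On the component of degree $n$, the operators $J,h,t$ become
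\[
\mathrm{Id},\qquad \partial,\qquad t\partial+n-m+2 .
\]
These formulas define a Jordan module $Q$ with $Q_n=P$ for all $n\in\mathbb Z$. By Lemma~\ref{lem:nu}, it suffices to bound the strip number of $\ell$ consecutive components of $Q^\vee$.

Let $\Ch_k$ be the Chebyshev polynomial, $\Ch_k(\cos\theta)=\cos k\theta$. Define $\phi\in P^*$ by summing the values of a polynomial over the $w$ roots of $\Ch_w$. Place $\phi$ in any degree $n_0$ of $Q^\vee$, and let $\Gamma$ be the submodule that it generates. The words of length at most $a$ in $t\partial$ and $\partial$ span the space $\huaD_a=\Span\{t^i\partial^j\mid i\le j\le a\}$. Therefore
\[
\Gamma_{n_0+a}=\phi\circ\huaD_a,\qquad (J\Gamma)_{n_0+a}=\phi\circ\huaD_{a-1}.
\]
The quotient $\Gamma/J\Gamma$ is a cyclic $\R[t,h]$-module, in which $t^ih^{a-i}\phi$ is the class of $\phi\circ t^i\partial^a$.

We have two relations in $\huaD_w$:
\begin{equation}\label{eq:two}
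\phi\circ \Ch_w(t)\partial^w=0,\qquad
\phi\circ\prod_{j=0}^{w/2-1}\big((t^2-1)\partial^2+t\partial-(2wj)^2\big)=0 .
\end{equation}
The first is clear. For the second, $\Ch_k$ is an eigenvector of $(t^2-1)\partial^2+t\partial$ with eigenvalue $k^2$, and
\[
\phi(\Ch_k)=\sum_{i=1}^w\cos\frac{k(2i-1)\pi}{2w}=0\quad\text{unless }2w\mid k.
\]
If $2w\mid k$ and $k<m\le w^2$, then $k=2wj$ with $j<w/2$, so the product kills $\Ch_k$.

By \eqref{eq:two}, the module $\Gamma/J\Gamma$ is annihilated by the coprime forms
\[
q_1=h^w\Ch_w(t/h),\qquad q_2=(t^2-h^2)^{w/2}
\]
of degree $w$. They generate all forms of degree at least $2w-1$. Hence $\phi\circ\huaD_a$ is independent of $a$ for $a\ge2w$. Its annihilator in $P$ is stable under $\partial$ and does not contain $1$, so it is zero. Thus $\Gamma$ agrees with $Q^\vee$ in all degrees at least $n_0+2w$.

For small real $\lambda$, the form $q_1+\lambda q_2$ is a nonzero multiple of $\prod_{i=1}^w(t-c_ih)$ with distinct real $c_i$. A given real number occurs among the $c_i$ for at most one $\lambda$. The images of the partial products filter $\Gamma/J\Gamma$ with factors that are strips or zero. So $\nu(\Gamma/J\Gamma)\le w$, and consequently $\nu(\Gamma/J^{\ell+2w}\Gamma)\le w(\ell+2w)$. This quotient has $Q^\vee[n_0+2w,n_0+2w+\ell)$ as a subquotient, and $n_0$ is arbitrary.
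\end{proof}

\begin{cor}\label{cor:nu}
For $0\le a<b$, we have $\nu(\huaP[a,b))\le\frac23(b^{3/2}-a^{3/2})+O(b^{4/3})$, with an absolute implied constant.
\end{cor}
\begin{proof}
The submodule $(h^m\huaP)[m,m+\ell)$ of $\huaP[m,m+\ell)$ is a shift of $\huaP[0,\ell)$. Proposition~\ref{pro:cheb}, with $\sqrt m\le w\le\sqrt m+2$, gives
\begin{equation}\label{eq:sweep}
\nu(\huaP[m,m+\ell))\le\ell\sqrt m+O(m+\ell)+\nu(\huaP[0,\ell)).
\end{equation}
This holds trivially for $m=0$ too. First cut $[0,b)$ into $O(\sqrt b)$ intervals of length at most $\sqrt b$, and use $\nu(\huaP[0,\ell))\le\ell^2$. We obtain $\nu(\huaP[0,b))=O(b^{3/2})$ for all $b$. Now cut $[a,b)$ into $O(b^{1/3})$ intervals of length at most $b^{2/3}$. On each of them the right side of \eqref{eq:sweep} is $\ell\sqrt m+O(b)$. The terms $\ell\sqrt m$ add up to at most $\int_a^b\sqrt x\,dx$.
\end{proof}

\subsection{From strips to stages}
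Modulo $\huaF_{N+1}$, the curve $E'$ lies in $\huaB\otimes P_{N-1}$. So $\lambda(E')\in\huaB/\huaF_{N+1}$ is defined for each linear form $\lambda$ on $P_{N-1}$.

\begin{pro}\label{pro:realize}
Let $0\le n<N\le2n+2$, and let $Q$ be a quotient module of $\huaP[n,N)$. Any explicit scheme of dense order $n$ can be extended by at most $N+\nu(Q)$ explicit stages so that, modulo $\huaF_{N+1}$, the span of its stages contains $\lambda(E')$ for every $\lambda\in P_{N-1}^*$ factoring through $Q_{N-1}$.
\end{pro}
\begin{proof}
We work modulo $\huaF_{N+1}$, and call an element available if it lies in the span of the stages constructed so far. If $a$ is available, one more stage makes $F(a)$ available.

\emph{The error equation.} There is a polynomial $g(t)$ of degree at most $n$ with available coefficients such that $g(0)=0$ and $g\equiv E$ modulo $\huaF_{n+1}$. Each $g(t)(\omega)$ has degree at most $|\omega|$, so $F(g(t))(\omega)$ has degree less than $|\omega|$ by \eqref{eq:F}. By interpolation, $N$ further stages make all coefficients of $F(g(t))$ available.

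Let $\huaL(t)=\sum_kt^k\huaL_k$ be the derivative of $F$ at $E(t)$:
\[
(\huaL(t)v)([\omega_1,\dots,\omega_r])=\sum_iv(\omega_i)\prod_{j\ne i}E(t)(\omega_j).
\]
The operator $\huaL_k$ raises the number of vertices by exactly $k+1$. Terms containing two factors from $\huaF_{n+1}$ lie in $\huaF_{2n+3}\subset\huaF_{N+1}$. Hence
\begin{equation}\label{eq:lin}
\huaL(t)v=F(g(t)+v)-F(g(t))\qquad\text{for all }v\in\huaF_{n+1}.
\end{equation}
Put $e=E'-g'$ and $\rho=F(g)-g'$. Both have coefficients in $\huaF_{n+1}$, and those of $\rho$ are available. Taking $v=E-g$ in \eqref{eq:lin} gives
\begin{equation}\label{eq:err}
e=\rho+\sum_k\huaL_k\,t^kJe .
\end{equation}
The parts $e_j,\rho_j$ of $e,\rho$ supported on trees with $j+1$ vertices lie in $\huaB\otimes P_j$, for $n\le j<N$.

\emph{Lifting the equation.} Choose a descending filtration of $Q$ by $\ell\le\nu(Q)$ strips with distinct nodes $c_1,\dots,c_\ell$. Let $x_i\in Q_{n_i}$ lift a generator of the $i$-th strip. Let $W$ have basis $\varepsilon_1,\dots,\varepsilon_\ell$, and put $W_{\le j}=\Span\{\varepsilon_i\mid n_i\le j\}$. Define surjections $\pi_j:W_{\le j}\to Q_j$ by $\pi_j(\varepsilon_i)=h^{j-n_i}x_i$.

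Both $tx_i-c_ihx_i$ and $Jx_i$ are combinations of the elements $h^{n_i+1-n_{i'}}x_{i'}$ with $i'>i$ and $n_{i'}\le n_i+1$. Their coefficients define a lower triangular matrix $C$ with diagonal $(c_i)$ and a strictly lower triangular matrix $A$. These map $W_{\le j}$ to $W_{\le j+1}$, and on $W_{\le j}$ we have
\[
\pi_{j+1}=h\pi_j,\qquad \pi_{j+1}C=t\pi_j,\qquad\pi_{j+1}A=J\pi_j .
\]
For $k<N$ put $j(k)=\max(k,n)$, and lift the class of $t^k$ in $Q_{j(k)}$ to $\tau_k\in W_{\le j(k)}$. Replacing each $t^k$ by $\tau_k$ in $\rho$ gives $\tilde\rho\in\huaF_{n+1}\otimes W$ with available coordinates. Let $\tilde e\in\huaF_{n+1}\otimes W$ be the solution of
\begin{equation}\label{eq:lift}
\tilde e=\tilde\rho+\sum_k(\huaL_k\otimes C^kA)\,\tilde e .
\end{equation}
Compare with \eqref{eq:err} and use induction on $j$. The part $\tilde e_j$ on trees with $j+1$ vertices lies in $\huaB\otimes W_{\le j}$, and $\pi_j\tilde e_j$ is the image of $e_j$ in $\huaB\otimes Q_j$. It follows that $\lambda(e)=\lambda\pi_{N-1}(\tilde e)$. So it suffices to make the coordinates of $\tilde e$ available.

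\emph{Solving the equation.} Since the $c_i$ are distinct, a lower triangular change of basis makes $C$ diagonal. It keeps $A$ strictly lower triangular. In the new coordinates \eqref{eq:lift} reads
\[
\tilde e^{(i)}=\tilde\rho^{(i)}+\huaL(c_i)\sum_{i'<i}a_{ii'}\,\tilde e^{(i')},\qquad i=1,\dots,\ell.
\]
As $g(c_i)$ and $F(g(c_i))$ are available, \eqref{eq:lin} shows that each of these equations costs one stage.
\end{proof}

\begin{thm}\label{thm:upper}
We have $d(p)\le\frac23p^{3/2}+O(p^{4/3})$ and $s(p)\le\frac{\sqrt2}{3}p^{3/2}+O(p^{4/3})$.
\end{thm}
\begin{proof}
Put $n=\lfloor p/2\rfloor$. Proposition~\ref{pro:realize} with $N=p$, $Q=\huaP[n,p)$ and the forms $\lambda=\int_0^t$ gives
\[
d(p)\le d(n)+p+\nu(\huaP[n,p)).
\]
Iterate down to $d(0)=0$ and apply Corollary~\ref{cor:nu}. The main terms telescope and the errors form a geometric series. This proves the first bound.

Next take $Q=M[n,p)$ and $\lambda=\int_0^1$, which factors through $M_{p-1}$. By Lemmas~\ref{lem:M} and~\ref{lem:nu},
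\[
s(p)\le d(n)+p+\nu(\huaP[0,\lceil p/2\rceil))\le2\cdot\tfrac23(p/2)^{3/2}+O(p^{4/3}).\qedhere
\]
\end{proof}

\section{Filtered pairs, nilpotency and the lower bound}\label{sec:lower}

In this section, we associate to a scheme two nested filtrations of its space of stages. We prove that if they grow in total by $K$ dimensions per degree, then $J^{K+2}$ has small rank on their quotient. The coefficient $1$ of $K$ in this exponent is what makes the lower bound sharp.

\subsection{Filtered pairs}
\begin{defi}
Let $W$ be a vector space with operators $C,A$ and a complete flag $W=W_0\supset\dots\supset W_s=0$ stable under both. Assume that $C$ is diagonalizable. A {\bf filtration} on the interval $[0,L]$ is a chain $U_0\subset\dots\subset U_L$ of subspaces of $W$ with $CU_j+AU_j\subset U_{j+1}$. A {\bf pair} consists of two filtrations $G_j\subset U_j$ such that
\[
(CA-AC-A^2)U_j\subset G_{j+2}\qquad(0\le j\le L-2).
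\]
Its {\bf module} is the Jordan module $Q=\bigoplus_{j=0}^LU_j/G_j$, with $h,t,J$ induced by $\mathrm{Id},C,A$. Its {\bf weight} on $[a,b]\subset[0,L]$ is
\[
(\dim U_b-\dim U_a)+(\dim G_b-\dim G_a).
\]
\end{defi}

A pair restricts to any subinterval. Every subquotient of $Q$ is the module of a pair $G'\subset U'$ lying between $G$ and $U$. The kernel and cokernel of $h^{b-a}:Q_a\to Q_b$ have dimension at most the weight on $[a,b]$.

For a subspace $X\subset W$, call $i$ a {\bf pivot} of $X$ if $X\cap W_{i-1}\ne X\cap W_i$. There are $\dim X$ pivots, and they remain pivots of any larger subspace. For $i\le i'$, let $X[i,i']$ be the image of $X\cap W_i$ in $W_i/W_{i'}$. Its dimension is the number of pivots in $(i,i']$. Let $T_{i,j}$ be the image of $U_j\cap W_i$ in $Q_j$, and let $T_i=\bigoplus_jT_{i,j}$. Then the spaces $G_j[i,i']\subset U_j[i,i']$ form a pair in $W_i/W_{i'}$, with module $T_i/T_{i'}$.

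\begin{pro}\label{pro:pair}
An $s$-stage diagonally implicit scheme of order $p$ gives a pair on $[0,p-1]$ with $\dim W=s$ and module $M$. If the scheme has dense order $p$, it gives such a pair with module $\huaP[0,p)$.
\end{pro}
\begin{proof}
Let $W=\C^s$, let $W_i$ consist of the vectors whose first $i$ coordinates vanish, and let $C=\operatorname{diag}(A\one)$. For a tree $\omega$ consider the vector $(k_i(\omega))_i\in W$ and the polynomial $E'(t)(\omega)$. For $\omega=\bullet$ they are $\one$ and $1$. By \eqref{eq:F}, passing from $\omega$ to $[\omega]$ applies $A$ and $J$ to them. Attaching a leaf to the root applies $C$ and $t$. So the order conditions include
\begin{equation}\label{eq:words}
b^{\mathsf T}w(C,A)\one=\int_0^1w(t,J)1
\end{equation}
for all words $w$ in two letters of length less than $p$.

Let $U_n$ be spanned by the vectors $w(C,A)\one$ with $w$ of length at most $n$. Suppose that a linear combination of them vanishes, and let $f\in P_n$ be the same combination of the $w(t,J)1$. Applying $b^{\mathsf T}C^j$ and \eqref{eq:words} gives $\int_0^1t^jf=0$ for $j\le p-1-n$. Hence $w(C,A)\one\mapsto w(t,J)1$ defines surjections $U_n\to M_n$ intertwining $\mathrm{Id},C,A$ with $h,t,J$. Take $G_n$ to be their kernels.

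For dense order, \eqref{eq:words} holds with any upper limit of integration and suitable $b$. Then $f=0$, and we obtain surjections $U_n\to P_n$.
\end{proof}

We start with a rough form of the nilpotency theorem.

\begin{lem}\label{lem:rough}
If a pair has weight $\mu$ on $[j,j+2]$, then $\dim J^{2\mu+2}Q_j\le(\mu+1)^2$.
\end{lem}
\begin{proof}
Mark the pivots of $U_{j+2}$ that are not pivots of $U_j$, and likewise for $G$. The marked indices, at most $\mu$ in number, separate the others into at most $\mu+1$ possibly empty intervals. For such an interval $(i,i']$, the spaces $U_a[i,i']$ and $G_a[i,i']$ are constant for $j\le a\le j+2$. So they are stable under $C$ and $A$, and $[C,A]=A^2$ on their quotient.

On this quotient $(\ad C)^kA=k!\,A^{k+1}$. Thus $A^k$ has trace zero for $k\ge2$, and $A$ is nilpotent. So a power of $\ad C$ kills $A$. As $\ad C$ is diagonalizable, we get $A^2=[C,A]=0$. In other words, $J^2T_{i,j}\subset T_{i',j+2}$.

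Now $h^2T_{i',j}$ has codimension at most $\mu$ in $T_{i',j+2}$. Also, $T_{i'+1,j}$ has codimension at most $1$ in $T_{i',j}$. By induction, if the $(a+1)$-st interval is $(i,i']$, then $J^{2a}Q_j$ lies in the sum of $h^{2a}T_{i,j}$ and a space of dimension at most $a(\mu+1)$. Crossing the last interval reaches $T_s=0$.
\end{proof}

\subsection{Regular pairs}
Each interval in the last proof used two factors $J$. The next lemma shows that, in an ungraded module, one factor per interval is enough.

\begin{lem}\label{lem:word}
Let $x,Y$ be operators with $xY-Yx=Y^2$, and let $w$ be a word of length $N$ in $x$ and $Y$. Then $Y^{N+1}$ is a linear combination of the words obtained by inserting one more letter $Y$ into $w$.
\end{lem}
\begin{proof}
For polynomials $f(\xi)$ of degree at most $n$, define operators $[f]_n$ linearly by
\[
[\xi(\xi+1)\cdots(\xi+a-1)]_n=Y^{n-a}x^a .
\]
Then $Y[f]_n=[f]_{n+1}$, and $x[f]_n=[(\xi+n)f]_{n+1}$ as in \eqref{eq:comm}. Number the positions of $w$ from the right, starting at $0$, and let $x$ occur at $s_1<\dots<s_k$. The words with one inserted $Y$ include $[f_j]_{N+1}$ for $0\le j\le k$, where
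\[
f_j=\prod_{i\le j}(\xi+s_i)\prod_{i>j}(\xi+s_i+1).
\]
For $j<k$, the polynomial $f_j$ does not vanish at $-s_{j+1}$, whereas $f_{j+1},\dots,f_k$ do. So $f_0,\dots,f_k$ form a basis of the polynomials of degree at most $k$. In particular their span contains $1$, and $[1]_{N+1}=Y^{N+1}$.
\end{proof}

A pair on $[0,L]$ is called {\bf regular} if, for some $c\in\C$, the maps $t-ch:Q_j\to Q_{j+1}$ are bijective for all $0\le j<L$.

\begin{pro}\label{pro:regular}
Consider a regular pair on $[0,L]$ such that $J^rQ=0$, where $r<L$. Put
\[
\beta=\dim U_1-\dim U_0,\qquad D=\Big\lfloor\frac{\dim U_L-\dim U_1}{L-r}\Big\rfloor .
\]
Then $\dim J^{\beta+D+2}Q_0$ is bounded in terms of $\beta$, $D$ and $L$ alone.
\end{pro}
\begin{proof}
\emph{Step 1. An ungraded module.}
All but finitely many $c$ have the stated property, so we may assume that $c$ is not an eigenvalue of $C$. Identify each $Q_j$ with $V=Q_0$ through $(t-ch)^j$. Then $h$ becomes an operator $u$ on $V$, and $J:Q_j\to Q_{j+1}$ becomes an operator $v_j$. The defining relations read
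\[
v_j-v_{j+1}=v_{j+1}v_j,\qquad uv_j=v_{j+1}u .
\]
With $v=v_0$, the first gives $v_j=v(1+jv)^{-1}$. So $J^a$ on $Q_0$ is $v^a$ times an invertible operator for $a\le L$. In particular $v^r=0$, and it suffices to bound the rank of $v^{\beta+D+2}$. The second relation gives
\begin{equation}\label{eq:uv}
uv=v(1+v)^{-1}u .
\end{equation}
In this proof, a submodule of $V$ is a subspace stable under $u$ and $v$. By \eqref{eq:uv}, moving $u$ past a polynomial in $v$ applies the automorphism $v\mapsto v/(1+v)$ of $\C[v]/(v^r)$. Hence the kernels and images of the powers of $u$ are submodules. For any subquotient $Z$, the spaces $v^aZ$ are submodules, and $v^a$ induces a surjection of $\C[u]$-modules $Z/vZ\to v^aZ/v^{a+1}Z$.

The projections $\pi_j:U_j\to V$ satisfy, on $U_j$,
\begin{equation}\label{eq:pi}
\pi_{j+1}=u\pi_j,\qquad\pi_{j+1}(C-c)=\pi_j,\qquad\pi_{j+1}A=v_j\pi_j .
\end{equation}
Let $H_i$ be the submodule generated by $\pi_1(U_1\cap W_i)$, so that $H_0=V$ and $H_s=0$. Call $i$ \emph{new} if it is a pivot of $U_1$ but not of $U_0$. There are $\beta$ new indices.

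\emph{Step 2. If $(i,i']$ contains no new index, then $u$ is diagonalizable and invertible on $H_i/H_{i'}$.}
The space $\bar U=U_0[i,i']=U_1[i,i']$ is stable under $C$ and $A$. The map $\pi_1$ induces $\varphi:\bar U\to H_i/H_{i'}$, and \eqref{eq:pi} with $j=0$ gives
\[
u\varphi=\varphi(C-c)^{-1},\qquad v\varphi=\varphi A(C-c)^{-1}.
\]
So the image of $\varphi$ is a submodule, and hence is all of $H_i/H_{i'}$. The claim follows because $(C-c)^{-1}$ is diagonalizable and invertible.

\emph{Step 3. The new indices.}
For a new index $i$, choose $z_i\in U_1\cap W_{i-1}$ outside $W_i$. Then $Z_i=H_{i-1}/H_i$ is generated by the class $\bar z_i$ of $\pi_1(z_i)$. So $v^aZ_i/v^{a+1}Z_i$ is a cyclic $\C[u]$-module generated by $v^a\bar z_i$, and its dimension does not increase with $a$. Let $d_i\le r$ be the number of $a\geq 0$ for which this dimension is at least $L$. Then $\dim v^{d_i}Z_i\le rL$. We claim that
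\begin{equation}\label{eq:depth}
\sum_{i\text{ new}}d_i\le D .
\end{equation}

Consider the vectors
\[
z_{i,a,\alpha}=(C-c)^{L-1-a-\alpha}A^az_i\in U_L\cap W_{i-1},\qquad 0\le a<d_i,\quad0\le\alpha\le L-1-a .
\]
By \eqref{eq:pi}, $\pi_L(z_{i,a,\alpha})=u^\alpha v_a\cdots v_1\pi_1(z_i)$. This lies in $H_{i-1}$, and its class in $Z_i$ is congruent to $u^\alpha v^a\bar z_i$ modulo $v^{a+1}Z_i$. For fixed $i$, these classes are therefore linearly independent. Discard the vector $z_{i,0,L-1}=z_i$. At least $d_i(L-r)$ vectors remain for each $i$.

The remaining vectors, for all $i$ together, are linearly independent modulo $U_1$. Indeed, suppose that a nontrivial combination lies in $U_1$, and let $i$ be the least index occurring in it. The combination lies in $U_1\cap W_{i-1}=\C z_i\oplus(U_1\cap W_i)$. Apply $\pi_L$ and reduce modulo $H_i$. The terms with larger index disappear, as does the component in $U_1\cap W_i$. We are left with a nontrivial relation among the classes of the $\pi_L(z_{i,a,\alpha})$ in $Z_i$, a contradiction. Thus $(L-r)\sum d_i\le\dim U_L-\dim U_1$, which is \eqref{eq:depth}.

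\emph{Step 4. Conclusion.}
Refine each $Z_i$ by the submodules $v^aZ_i$, $a\le d_i$. We obtain a descending filtration of $V$ by submodules with three kinds of factors:
\begin{itemize}
\item at most $\beta+1$ on which $u$ is diagonalizable and invertible;
\item at most $D$ on which $v=0$;
\item at most $\beta$ of dimension at most $L^2$.
\end{itemize}
Write $V=V'\oplus V''$, with $u$ nilpotent on $V'$ and invertible on $V''$. Both summands are submodules, and the filtration splits accordingly. On $V'$ the factors of the first kind vanish, so $v^D$ has rank at most $\beta L^2$ there.

On $V''$ put $X=u^{-1}$ and $Y=u^{-1}v$. By \eqref{eq:uv}, we have $[X,Y]=Y^2$ and $Y^aV''=v^aV''$. Let $x$ be the nilpotent part of $X$. Since $Y$ is nilpotent, a power of $\ad X$ kills $Y$. So the semisimple part of $X$ commutes with $Y$, and $[x,Y]=Y^2$. Being a polynomial in $X$, the operator $x$ preserves all submodules. It vanishes on the factors of the first kind.

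Read the filtration from the top, and form a word $w$ from right to left. Write $x$ for each factor of the first kind and $Y$ for each factor of the second kind. Its length is at most $\beta+D+1$. Each letter carries its term of the filtration into the next one, and each factor of the third kind contributes at most $L^2$ dimensions to the image. So $w$ has rank at most $\beta L^2$. The same holds after inserting a letter $Y$, since $Y$ preserves all terms. By Lemma~\ref{lem:word}, the rank of $Y^{\beta+D+2}$ is at most $(\beta+D+2)\beta L^2$.
\end{proof}

\subsection{The nilpotency theorem}
\begin{thm}\label{thm:nil}
Let $K\ge0$ be an integer and $0<\eta<1$. For every sufficiently large $L$ there is a constant $\kappa=\kappa(K,\eta,L)$ such that every pair on $[0,L]$ of weight at most $(K+1-\eta)L$ satisfies
\[
\dim J^{K+2}Q_j\le\kappa\qquad\text{for all }j.
\]
\end{thm}
The point is that $\kappa$ does not depend on $\dim W$.

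\begin{proof}
We use induction on $K$, for all $\eta$ at once. A quantity is called \emph{bounded} if it is bounded in terms of $K,\eta,L$. The symbol $O(1)$ denotes a bound depending on $K,\eta$ only.

The powers of $h$ commute with $J$ and have bounded kernels and cokernels within $[0,L]$. So the ranks of $J^a:Q_j\to Q_{j+a}$, for $0\le j\le L-a$, differ by bounded amounts. We may therefore restrict to any subinterval of length at least $K+2$. We may also pass to a submodule of bounded codimension, or to the quotient by a submodule of bounded dimension.

\emph{Step 1. Normalization.}
Put $\epsilon=\eta/(10K+10)$. By averaging, there is a $j$ between $(1-2\epsilon)L$ and $(1-\epsilon)L$ such that the weight $\mu$ on $[j,j+2]$ is $O(1)$. Put $r=2\mu+2$ and $L'=j+r$, and restrict to $[0,L']$. By Lemma~\ref{lem:rough}, $J^rQ$ has dimension $O(1)$ in degree $L'$, and hence has bounded dimension. Replace $Q$ by $Q/J^rQ$. This enlarges $G_{L'}$ by $O(1)$ dimensions, so the weight on $[0,L']$ is now at most $(K+1-\eta/2)L'$.

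Next replace $Q$ by the submodule generated by $Q_0$. Its codimension is bounded, since it contains every $h^aQ_0$. Then factor out the largest submodule vanishing in degree $L'$. Its dimension is bounded, since its part of degree $a$ is killed by $h^{L'-a}$. The first operation keeps $U_0$ and shrinks $U_{L'}$. The second keeps $G_{L'}$ and enlarges $G_0$. So neither increases the weight on $[0,L']$. We have arranged that
\begin{enumerate}
\item[(a)] $J^rQ=0$;
\item[(b)] no nonzero element of degree less than $L'$ is killed by all of $h,t,J$;
\item[(c)] $Q$ is generated by $Q_0$, that is, the analogue of (b) holds in $Q^\vee$.
\end{enumerate}

\emph{Step 2. Singular pencils.}
Let $\xi$ be an indeterminate, and let $r\le j<L'-r$. Suppose that $t-\xi h:Q_j\to Q_{j+1}$ is not injective over $\C(\xi)$. Choose a nonzero $z(\xi)\in Q_j[\xi]$ in its kernel. Replace $z$ by the last nonzero $J^az$, where $a<r$ by (a). By \eqref{eq:comm}, we then have
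\begin{equation}\label{eq:z}
Jz(\xi)=0,\qquad tz(\xi)=\xi hz(\xi).
\end{equation}
The coefficients of the polynomials $h^bz(\xi)$, $b\ge0$, span a submodule $Q''$ killed by $J$. Each $h^bz$ satisfies \eqref{eq:z}, and by (b) it is nonzero as long as it lies in degree at most $L'$. By \eqref{eq:z}, $h$ kills its leading coefficient. Hence
\begin{equation}\label{eq:down}
JQ''=0,\qquad \dim Q''_a\text{ is strictly decreasing for }j+r\le a\le L'.
\end{equation}
If instead $t-\xi h:Q_j\to Q_{j+1}$ is not surjective, apply the same argument to $Q^\vee$, using (c). We get a submodule $Q'\subset Q$ such that
\begin{equation}\label{eq:up}
JQ\subset Q',\qquad\dim (Q/Q')_a\text{ is strictly increasing for }0\le a\le j-r .
\end{equation}

Apply this to the last $j$ at which surjectivity fails and to the first $j$ at which injectivity fails, when they exist. It follows that $[0,L']$, apart from $O(1)$ unit intervals, is a union of at most three non-overlapping intervals. On each of them, either \eqref{eq:up} holds, or \eqref{eq:down} holds, or the pair is regular. Weights are nonnegative and additive. So for large $L$ one of these intervals, say $I$, has length $|I|\ge\sqrt L$ and weight at most $(K+1-\eta/4)|I|$. Restrict to $I$.

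\emph{Step 3. The three cases.}
In case \eqref{eq:up}, passing from $Q$ to $Q'$ lowers the growth of $\dim U$ over $I$ by at least $|I|$. In case \eqref{eq:down}, passing from $Q$ to $Q/Q''$ does the same for $\dim G$. The new pair has weight at most $(K-\eta/4)|I|$. This is impossible if $K=0$. If $K\geq1$, then by induction $J^{K+1}$ has bounded rank on $Q'$ or on $Q/Q''$, respectively. Since $JQ\subset Q'$ or $JQ''=0$, the operator $J^{K+2}$ has bounded rank on $Q$.

Suppose finally that the pair is regular on $I$. Then $\dim Q_a$ is constant, so $\dim U$ and $\dim G$ grow equally. Each grows by at most $\frac12(K+1-\eta/4)|I|$. Put $\ell=\lfloor\sqrt{|I|}\rfloor$. Averaging over the subintervals $[n,n+\ell]\subset I$, we find for large $L$ one with
\[
(\dim U_{n+1}-\dim U_n)+\frac{\dim U_{n+\ell}-\dim U_{n+1}}{\ell-r}<K+1 .
\]
Proposition~\ref{pro:regular} applies on $[n,n+\ell]$ with $\beta+D\le K$. So $J^{K+2}$ has bounded rank in this case too.
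\end{proof}

\subsection{Counting stages}
\begin{thm}\label{thm:lower}
A diagonally implicit scheme of order $p$ has at least $(\frac{\sqrt2}{3}-o(1))p^{3/2}$ stages. One of dense order $p$ has at least $(\frac23-o(1))p^{3/2}$ stages.
\end{thm}
\begin{proof}
Take the pair from Proposition~\ref{pro:pair}, and put $m_n=\dim Q_n$. Fix $K\ge1$, and put $r=K+2$. Fix $L>r$ large enough for Theorem~\ref{thm:nil} with $\eta=\frac12$. Implied constants depend only on $K$ and $L$.

Consider an interval $[n,n+L]\subset[0,p-1]$. For $0\le i\le s$ define
\begin{align*}
\beta(i)&=\dim(U_{n+L}\cap W_i)-\dim(U_n\cap W_i),\\
\gamma(i)&=\dim(G_{n+L}\cap W_i)-\dim(G_n\cap W_i),
\end{align*}
and put $\mu(i)=\beta(i)+\gamma(i)$ and $B=\beta(0)$. The functions $\beta,\gamma$ count pivots greater than $i$, so they decrease to zero in steps of at most $1$. Since $|\beta(0)-\gamma(0)|=|m_{n+L}-m_n|\le L$, we have $\mu(0)\le2B+L$. Moreover,
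\begin{equation}\label{eq:tent}
\dim T_{i,n+L}-\dim T_{i,n}=\beta(i)-\gamma(i)\le\min\big(\mu(i),\,2B-\mu(i)\big).
\end{equation}

Choose $0=i_0<\dots<i_e=s$ so that each difference $\mu(i_a)-\mu(i_{a+1})$ is at most $KL+1$, and all but the last are at least $KL$. Then $e=O(B+1)$. Write $i=i_a$ and $i'=i_{a+1}$. The pair in $W_i/W_{i'}$ has weight $\mu(i)-\mu(i')\le(K+\frac12)L$ on $[n,n+L]$. By Theorem~\ref{thm:nil}, for $n\le j\le n+L-r$ the space $J^rT_{i,j}$ lies in $T_{i',j+r}$ up to $O(1)$ dimensions. By Lemma~\ref{lem:M}(2), it has dimension at least $\dim T_{i,j}-2r$. Therefore
\[
\dim T_{i,j+r}-\dim T_{i',j+r}\le\dim T_{i,j+r}-\dim T_{i,j}+O(1).
\]
Sum over $j$. The right side telescopes to $\sum_{k=0}^{r-1}(\dim T_{i,n+L-k}-\dim T_{i,n+k})+O(1)$. Lemma~\ref{lem:M}(2) also gives $\dim T_{i,j+1}\ge\dim T_{i,j}-2$, so this is at most $r(\beta(i)-\gamma(i))+O(1)$.

Now sum over $a$ and use \eqref{eq:tent}. The numbers $\mu(i_0),\dots,\mu(i_{e-1})$ are at least $KL$ apart. The function $\min(x,2B-x)$ on $[0,2B]$ is unimodal, with integral $B^2$ and maximum $B$, and it is negative beyond $2B$. Hence
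\[
(L-r+1)(m_n-L)\le\sum_{j=n+r}^{n+L}m_j\le\frac{rB^2}{KL}+O(B+1).
\]
Solving for $B$ gives
\[
\dim U_{n+L}-\dim U_n\ge\theta L\sqrt{m_n}-O(1),\qquad\theta=\sqrt{\frac{K(L-K-1)}{(K+2)L}} .
\]
Add these inequalities for $n=0,L,2L,\dots$. Since $\dim W=s$, we obtain
\[
s\ge\theta\sum_{n=0}^{p-1}\sqrt{m_n}-O(p).
\]
The sum is asymptotic to $\frac{\sqrt2}{3}p^{3/2}$ when $m_n=\min(n+1,p-n)$, and to $\frac23p^{3/2}$ when $m_n=n+1$. Finally, $\theta$ is arbitrarily close to $1$ if first $K$ and then $L$ are large.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together prove Theorem~\ref{thm:main}.

\section{Stages in the Lie-Butcher post-group}\label{sec:lie}

In this section, we transfer the asymptotic formula to integrators on manifolds. The argument is that of Munthe-Kaas \cite{Mu}, written in terms of the post-group.

Let $\g$ be the completed free post-Lie algebra on one generator $\bullet$, with its filtration $\huaF_n$ by degree. By \cite[Section 5]{BGST}, the set $\exp(\g)$ of group-like elements in its completed enveloping algebra is a post-group, whose sub-adjacent group is the Lie-Butcher group. The exact flow is the exponential $\Phi(t)=\exp_{*_\rhd}(t\bullet)$ for the sub-adjacent product. It satisfies $\Phi'=\Phi\cdot(\Phi\rhd\bullet)$.

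\begin{defi}
An explicit $s$-stage {\bf Lie group scheme} consists of $g_1,\dots,g_{s+1}\in\exp(\g)$ such that each $g_i$ is a finite, possibly empty, product of real powers of the elements
\[
g_j\rhd\exp(\bullet)=\exp(g_j\rhd\bullet),\qquad j<i.
\]
It has order $p$ if $g_{s+1}\equiv\Phi(1)$ modulo $\huaF_{p+1}$.
\end{defi}

Thus evaluations of the vector field are counted and exponentials are not.

\begin{cor}
The least number of stages of an explicit Lie group scheme of order $p$ equals $s(p)$. In particular, it is asymptotic to $\frac{\sqrt2}{3}p^{3/2}$.
\end{cor}
\begin{proof}
Formal vector fields on $\R^d$ divisible by $h$ form a post-Lie algebra with zero bracket and $X\rhd Z=Z'X$. In its enveloping algebra, $\exp(X)\rhd Z=Z(y+X(y))$. For a vector field $f$, consider the homomorphism $\bullet\mapsto hf$. It sends $\log\Phi(1)$ to the increment of the exact flow. It sends a Lie group scheme to an explicit Runge-Kutta method with the same number of stages and with coefficients independent of $f$. So order $p$ requires $s(p)$ stages.

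Conversely, $u=\log\Phi$ solves a polynomial equation $u'=\Psi(u)$ on the finite-dimensional space $\g/\huaF_{p+1}$. Here $\Psi(u)$ is obtained from $\exp(u)\rhd\bullet$ by applying the series $\ad u/(1-e^{-\ad u})$. Let $\sigma_h$ multiply degree $n$ by $h^n$. Then $\sigma_h\Psi(u)=h\Psi(\sigma_hu)$.

Apply an explicit method of order $p$ to this equation, starting at $0$. Let $u_1,\dots,u_s$ be its internal values and $u_{s+1}$ its result for step size $1$. For step size $h$ the result is $\sigma_hu_{s+1}$, while $u(h)=\sigma_hu(1)$. Their difference is $O(h^{p+1})$, so $u_{s+1}=u(1)$ in $\g/\huaF_{p+1}$.

By induction, $u_i$ lies in the Lie algebra generated by the elements $\exp(u_j)\rhd\bullet$ with $j<i$. The corresponding connected subgroup of the nilpotent Lie group $\exp(\g/\huaF_{p+1})$ is generated by their one-parameter subgroups. So we can successively choose products $g_i$ of the required form with $g_i\equiv\exp(u_i)$.
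\end{proof}

\begin{rmk}
Theorem~\ref{thm:main} is asymptotic. It gives no new value of $s(p)$ for an individual $p$, and we have not controlled the size of the coefficients or the stability of the methods. Nevertheless, $\lceil\frac{\sqrt2}{3}p^{3/2}\rceil$ reproduces all eight values in \eqref{eq:values}. For $p=10$ it equals $15$, the number of stages in Stepanov's methods. We do not know whether this agreement persists.
\end{rmk}

\noindent
{\bf Problem.} Determine the order of growth of $s(p)-\frac{\sqrt2}{3}p^{3/2}$.

\begin{thebibliography}{99}

\bibitem{BGST} C. Bai, L. Guo, Y. Sheng and R. Tang, Post-groups, (Lie-)Butcher groups and the Yang-Baxter equation, \emph{Math. Ann.} 388 (2024), 3127--3167.

\bibitem{Bu65} J. C. Butcher, On the attainable order of Runge-Kutta methods, \emph{Math. Comp.} 19 (1965), 408--417.

\bibitem{Bu72} J. C. Butcher, An algebraic theory of integration methods, \emph{Math. Comp.} 26 (1972), 79--106.

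\bibitem{Bu75} J. C. Butcher, An order bound for Runge-Kutta methods, \emph{SIAM J. Numer. Anal.} 12 (1975), 304--315.

\bibitem{Bu85} J. C. Butcher, The non-existence of ten stage eighth order explicit Runge-Kutta methods, \emph{BIT} 25 (1985), 521--540.

\bibitem{CV} G. J. Cooper and J. H. Verner, Some explicit Runge-Kutta methods of high order, \emph{SIAM J. Numer. Anal.} 9 (1972), 389--405.

\bibitem{HNW} E. Hairer, S. P. N{\o}rsett and G. Wanner, \emph{Solving Ordinary Differential Equations I}, 2nd ed., Springer, 1993.

\bibitem{HH} J. He and J. Huang, Low stage and high order explicit Runge-Kutta methods via $Q$- and $D$-conditions: several construction details, arXiv:2605.16995.

\bibitem{Kh} S. Khashin, A symbolic-numeric approach for solving the Butcher equations, \emph{Can. Appl. Math. Q.} 17 (2009), 555--569.

\bibitem{Mu} H. Munthe-Kaas, High order Runge-Kutta methods on manifolds, \emph{Appl. Numer. Math.} 29 (1999), 115--127.

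\bibitem{OZ} B. Owren and M. Zennaro, Order barriers for continuous explicit Runge-Kutta methods, \emph{Math. Comp.} 56 (1991), 645--661.

\bibitem{St} M. Stepanov, On Runge-Kutta methods of order 10, \emph{Electron. Trans. Numer. Anal.} 63 (2025), 609--626.

\bibitem{Ste} H. J. Stetter, The defect correction principle and discretization methods, \emph{Numer. Math.} 29 (1978), 425--443.

\end{thebibliography}

\end{document}
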